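\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\title{Nonanalyticity of densities of states\\ of random operators with bounded disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\qed}{\hspace*{\fill}$\square$}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}
\maketitle

\begin{abstract}
The Anderson model on $\Z^d$ with potential uniformly distributed on $[-W,W]$
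has long been known to have an analytic density of states in the middle of
the spectrum if $W$ is large. We study how far this analyticity extends.

We prove, in every dimension and for all $W$ outside a set of Hausdorff
dimension zero, that the density of states is analytic at no point of the two
bands $\pm W+[-2d,2d]$. For $W\le 2d$ the bands cover the spectrum, which is
therefore a natural boundary of the averaged Green function. For $W\ge 4d$,
and for all $W$ in one dimension, the density of states is analytic off the
bands, so that its singular set is determined exactly.

The singularities come from regions where the random potential takes a
boundary value. To exclude cancellations between these regions we continue
the coupling constant to the imaginary axis, where their contributions at a
given energy have a common sign. The result on the bands holds for bounded
distributions with power law behavior or an isolated atom at the ends of the
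support. Applications to the Lyapunov exponent and to the Bernoulli model are
included.
\end{abstract}

\newpage
\tableofcontents

\section{Introduction}

Start with a single site carrying a potential drawn uniformly from $[-W,W]$.
Its density of states is constant on this interval and jumps at both ends.
Now couple a few such sites by hopping. The density becomes smoother, as it is
an average over more random parameters, but one expects a kink at each energy
that is an eigenvalue when all potentials sit at $\pm W$. With more sites the
kinks become weaker and more numerous, and they come with both signs. What is
left of them on an infinite lattice? Do they cancel, leaving a density of
states that is analytic inside the spectrum? If they do not, where are the
singularities?

We take up these questions for the Anderson model \cite{and58} on $\Z^d$. We
show that, for all $W$ outside a set of Hausdorff dimension zero, the
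singularities survive and fill the two bands $\pm W+[-2d,2d]$. No assumption
is made on the dimension, on the strength of the disorder, or on localization.
At weak disorder the density of states is thus nowhere analytic on the
spectrum.

The guiding idea comes from the bifurcation theory of Zmarrou and Homburg
\cite{zmahom07} for random diffeomorphisms with bounded noise. There the
derivative of the transfer operator contains a term coming from the boundary
of the noise domain. Stationary densities nevertheless depend smoothly on
parameters, so that bifurcations show up only through flat functions. In one
dimension, bifurcations are located by the orbits along which every random
parameter takes a boundary value. Their effect is measured by the rate of
escape from a region that used to be invariant. We carry this picture over to
random operators. The region is a cube on which the potential is close to its
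largest value, and the escape rate is the imaginary part of an eigenvalue.

Locating possible singularities in this way does not prove that they are
present. They are dense, and their sum has no sign. We deal with this by
letting the coupling constant become complex. Analyticity in the energy, for a
real coupling outside a polar set, forces a decay rate at least $c/y$ at the
imaginary coupling $iy$. At that coupling the potential absorbs, and a cube of
side $L$ on which it almost vanishes is a trap with escape rate of order
$1/(Ly)$. The main point is that the weakly damped states near a given energy
all oscillate in phase, so that nothing can cancel the trap. For large $L$ the
two rates contradict each other.

The setup and the results are presented in Section~\ref{subsec_operators}, for
a single operator, and in Section~\ref{subsec_families}, for the family
obtained by varying $W$. Section~\ref{sec_resolvents} introduces the Taylor
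coefficients of the averaged resolvent. Section~\ref{sec_complex} bounds them
from above at imaginary coupling, assuming analyticity.
Sections~\ref{sec_traps} and \ref{sec_escape} construct the traps, derive the
lower bounds and prove the main theorem. Section~\ref{sec_1D} uses a transfer
operator to treat the gap between the bands in one dimension.
Section~\ref{sec_cases} works out the uniform and the Bernoulli distribution.
The statement on phases is a fact about dissipative matrices, proved in
Appendix~\ref{sec_dissipative}.

Most of the literature on the regularity of the density of states gives
positive results. For the Cauchy distribution it is explicit and analytic
\cite{llo69}. Edwards and Thouless \cite{edwtho71} showed that for the uniform
distribution at large disorder it is analytic in the middle of the spectrum.
Theirs is the work closest to the present one. Further results on analyticity
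or smoothness at large disorder, or in the localized regime, are in
\cite{confrospe84,bovcamkleper88,belhis07,kamkrinak12,dolkrimal20}, and
recently in \cite{kam26,disfresch26}. In one dimension Simon and Taylor
\cite{simtay85} proved that the density of states for the uniform distribution
is $C^\infty$ for every $W$; see also \cite{camkle86}.

In the opposite direction there are the Lifshitz singularities at the edges of
the spectrum \cite{lif64}. Singular behavior inside the spectrum is known for
distributions with atoms, such as the one dimensional Bernoulli model at large
coupling \cite{simtay85,carklemar87}; see \cite{nieluc85} for a formal analysis
of binary chains. In quantum percolation, finite clusters produce a dense set
of atoms of the density of states \cite{chaetal86}, and our traps are modeled on
these clusters. That rare homogeneous regions can destroy analyticity on a
whole interval is the insight of Griffiths \cite{gri69} for diluted magnets.
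For the uniform distribution we know of no earlier proof, in any dimension,
that analyticity fails at an interior point of the spectrum.

\subsection{Random operators}\label{subsec_operators}

Let $d\ge1$ and let $A$ be the adjacency operator on $\ell^2(\Z^d)$,
$$
(A\psi)(x)=\sum_{|x'-x|=1}\psi(x').
$$
Its spectrum is $[-2d,2d]$. Let $v_x$, $x\in\Z^d$, be independent copies of a
nonconstant bounded random variable. After an affine change we may assume that
the support of its distribution lies in $[-1,1]$ and contains $-1$ and $1$. For
$W>0$ consider
$$
H_W=A+Wv ,
$$
where $v$ acts by multiplication. The density of states measure $N_W$ and the
averaged Green function $g_W$ are given by
$$
\int f\,dN_W=\E\langle\delta_0,f(H_W)\delta_0\rangle,\qquad
g_W(z)=\int\frac{dN_W(E)}{z-E},\quad \im z>0 .
$$
The almost sure spectrum of $H_W$ is the support of $N_W$ and equals
$[-2d,2d]+W\operatorname{supp}v_0$, see \cite{carlac90}.

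\begin{definition}
The density of states is {\em analytic at} $E\in\R$ if $N_W$ has a real
analytic density on a neighborhood of $E$. Otherwise $E$ is a {\em singular
energy}.
\end{definition}

Equivalently, the density of states is analytic at $E$ if $g_W$ extends
holomorphically from the upper half plane to a neighborhood of $E$. One
direction follows by pushing the contour of integration near $E$ into the lower
half plane, the other from Stieltjes inversion.

The two constant potentials $\pm W$ give the {\em boundary bands}
$$
{\cal B}_W^\pm=\pm W+[-2d,2d],\qquad {\cal B}_W={\cal B}_W^-\cup{\cal B}_W^+ .
$$
For the uniform distribution the following result confines the singular
energies to these bands. It is included to show that the main theorem is sharp.
The case $W\ge4d$ is obtained by the method of \cite{edwtho71} and we claim no
novelty for it.

\begin{theorem}\label{thm_gap}
Let $v_0$ be uniformly distributed on $[-1,1]$. If $d=1$ or $W\ge4d$, the
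density of states is analytic at every $E\notin{\cal B}_W$.
\end{theorem}

The proof is in Sections~\ref{sec_1D} and \ref{sec_uniform}.

\subsection{Families of random operators}\label{subsec_families}

We now fix $d$ and the distribution of $v_0$, and regard $W$ as a parameter.

\begin{definition}
The boundary value $1$ is {\em regular} if one of the following holds.
\begin{description}
\item[(H1)] There is $p\ge1$ so that
$\varepsilon^{p}\le\P(v_0\ge1-\varepsilon)\le\varepsilon^{1/p}$ for all small
$\varepsilon>0$.
\item[(H2)] The point $1$ is isolated in the support of the distribution of
$v_0$.
\end{description}
The boundary value $-1$ is regular if $1$ is regular for $-v_0$.
\end{definition}

Condition (H1) covers the uniform, triangular, semicircle and all beta
distributions. Condition (H2) covers all finitely supported distributions.
Recall that a Borel subset of $\C$ is polar if it has zero logarithmic
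capacity. Such a set has Hausdorff dimension zero, and a countable union of
such sets is polar \cite{ran95}. The following is our main result. Its proof
is completed in Section~\ref{sec_escape}.

\begin{theorem}\label{thm_main}
Let $d\ge1$. There is a polar set ${\cal E}$ so that the following holds for
all $W\in(0,\infty)\setminus{\cal E}$. If the boundary value $1$ is regular,
every point of ${\cal B}_W^+$ is a singular energy. If the boundary value $-1$
is regular, every point of ${\cal B}_W^-$ is a singular energy.
\end{theorem}

For Anderson's original model this gives the following description.

\begin{theorem}\label{thm_uniform}
Let $v_0$ be uniformly distributed on $[-1,1]$ and let
$W\in(0,\infty)\setminus{\cal E}$.
\begin{itemize}
\item If $W\le2d$, the density of states is analytic at no point of the
spectrum, and $g_W$ cannot be continued across any point of the spectrum.
\item If $d=1$ or $W\ge4d$, the set of singular energies equals ${\cal B}_W$.
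\end{itemize}
\end{theorem}

The singularities are unrelated to the spectral type. They occur in one
dimension, where all states are localized. They also occur throughout the
spectrum at weak disorder in $d\ge3$, where absolutely continuous spectrum has
been announced in \cite{ope26}.

\begin{remark}
We do not prove that ${\cal E}$ is empty, and the proof does not decide whether
a prescribed $W$ lies in it. For the uniform distribution with $d\ge2$ and
$2d<W<4d$, we leave open whether the density of states is analytic between the
two bands.
\end{remark}

\section{Averaged resolvents}\label{sec_resolvents}

The unitary map $\psi(x)\mapsto(-1)^{x_1+\cdots+x_d}\psi(x)$ fixes $\delta_0$
and conjugates $-H_W$ to $A+W(-v)$. It is therefore enough to prove
Theorem~\ref{thm_main} for ${\cal B}_W^+$. We measure the potential from its
upper boundary value by writing
$$
u_x=1-v_x\in[0,2].
$$
Note that $\P(u_0\ge1)>0$. For real $w$ and $\im z>0$ put
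$$
G(z,w)=\E\langle\delta_0,(z-A+wu)^{-1}\delta_0\rangle .
$$
Then $G(z,W)=g_W(z+W)$. We have to show that $G(\cdot,W)$ cannot be continued
across any point of $[-2d,2d]$.

For $\lambda\in\R$, $h>0$, an integer $m\ge1$ and complex $w$ with
$\im w>-h/4$, define
\begin{equation}\label{defK}
K=\Bigl(1+\frac ih\,(A-wu-\lambda)\Bigr)^{-1},\qquad
J_m(\lambda,h,w)=\E\langle\delta_0,K^m\delta_0\rangle .
\end{equation}

\begin{lemma}\label{lem_taylor}
The function $w\mapsto J_m(\lambda,h,w)$ is holomorphic on $\{\im w>-h/4\}$ and
bounded there by $2^m$. For $\im w\ge0$ one has $\|K\|\le1$ and $|J_m|\le1$.
For real $w$ and $|\zeta|<h$,
\begin{equation}\label{taylor}
G(\lambda+ih+\zeta,w)=\frac1{ih}\sum_{m\ge0}J_{m+1}(\lambda,h,w)
\Bigl(\frac{i\zeta}h\Bigr)^m .
\end{equation}
\end{lemma}

\noindent{\sc Proof.}
The operator to be inverted in (\ref{defK}) has real part $1+(\im w)u/h$. This
is at least $1/2$ if $\im w>-h/4$ and at least $1$ if $\im w\ge0$. Hence $K$
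exists, is holomorphic in $w$, and has norm at most $2$, respectively $1$.
Since $(\lambda+ih-A+wu)^{-1}=K/(ih)$, formula (\ref{taylor}) is a Neumann
series.
\qed

\section{Complex coupling}\label{sec_complex}

In this section analyticity at one real coupling is turned into an estimate at
imaginary coupling. The argument belongs to the theory of separate analyticity
that goes back to Hartogs and Bernstein, see \cite{sic69}. It uses no
regularity of the boundary values.

We need two classical facts. Let $F_m$ be subharmonic functions on an open set
$\Omega\subset\C$, uniformly bounded from above. Let $F=\limsup_mF_m$ and let
$F^*\ge F$ be its upper semicontinuous regularization.
\begin{itemize}
\item (Brelot--Cartan, \cite[Section~3.4]{ran95}.) One has $F=F^*$ outside a
polar set.
\item (Hartogs, \cite[Theorem~1.6.13]{hor90}.) If $F\le a$ on an open set
$\Omega'\subset\Omega$ and $\varepsilon>0$, then on each compact subset of
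$\Omega'$ one has $F_m\le a+\varepsilon$ for all large $m$.
\end{itemize}

\begin{proposition}\label{prop_upper}
There is a polar set ${\cal E}$ with the following property. Suppose that
$W\in(0,\infty)\setminus{\cal E}$ and that the density of states is analytic at
some point of ${\cal B}_W^+$. Then there are a nonempty open interval
$I\subset(-2d,2d)$ and constants $h,c,C>0$ so that
\begin{equation}\label{upper}
|J_m(\lambda,h,iy)|\le Ce^{-cm/y}
\qquad\text{for all }\lambda\in I,\ y\ge1,\ m\ge1 .
\end{equation}
\end{proposition}

\noindent{\sc Proof.}
For rational $\lambda_0$ and rational $h>0$, consider
$$
F_m(w)=\frac1m\log|J_m(\lambda_0,h,w)|
$$
on $\{\im w>-h/4\}$. These functions are subharmonic (or identically $-\infty$)
and at most $\log2$. Let ${\cal E}$ be the union, over all rational pairs
$(\lambda_0,h)$, of the polar sets outside which $F=F^*$.

Take $W$ as in the statement. Analyticity is an open condition, so
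$G(\cdot,W)$ extends holomorphically to a disc centered at a point of
$(-2d,2d)$. Choose rational $\lambda_0\in(-2d,2d)$ and $h>0$ so that this disc
contains the disc with center $\lambda_0+ih$ and radius $4h$. By
(\ref{taylor}), $F(W)\le-\log4$. As $W\notin{\cal E}$, also $F^*(W)\le-\log4$.
Upper semicontinuity gives $F\le-\log(7/2)$ on a complex neighborhood of $W$.
By Hartogs' lemma there are $0<w_1<W<w_2$ and a constant $C_1$ with
$$
|J_m(\lambda_0,h,w)|\le C_13^{-m}\qquad\text{for }w\in[w_1,w_2],\ m\ge1 .
$$

For $w\in[w_1,w_2]$ the series (\ref{taylor}) thus continues $G(\cdot,w)$ to
the closed disc with center $\lambda_0+ih$ and radius $5h/2$, with a bound
independent of $w$. Put $I=(\lambda_0-h/2,\lambda_0+h/2)\cap(-2d,2d)$. Cauchy's
estimate on the circle with center $\lambda+ih$ and radius $2h$ gives $C\ge1$
with
$$
|J_m(\lambda,h,w)|\le C2^{-m}
\qquad\text{for }\lambda\in I,\ w\in[w_1,w_2],\ m\ge1 .
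$$

Finally, $w\mapsto J_m(\lambda,h,w)$ is holomorphic near the closed upper half
plane and bounded by $1$ on it. The Poisson inequality yields
$$
\log|J_m(\lambda,h,iy)|\le\omega(y)(\log C-m\log2),\qquad
\omega(y)=\frac1\pi\int_{w_1}^{w_2}\frac{y\,dw}{w^2+y^2}.
$$
For $y\ge1$ one has $(w_2-w_1)/(\pi(1+w_2^2)y)\le\omega(y)\le1$. This proves
(\ref{upper}).
\qed\\

It matters that $c$ does not depend on $\lambda\in I$, since $\lambda$ will be
chosen after $c$.

\section{Traps}\label{sec_traps}

From here until the end of Section~\ref{sec_escape} the coupling is $w=iy$ with
$y$ large, so that
\begin{equation}\label{Kiy}
K=\Bigl(1+\frac ih\,(A-iyu-\lambda)\Bigr)^{-1}.
\end{equation}
The term $-iyu$ absorbs strongly, except at sites where the potential is close
to its boundary value.

Let $Q=\{1,\ldots,L\}^d$ and write $A_Q$ for the restriction of $A$ to
$\ell^2(Q)$. For $1\le k\le L$ the function
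\begin{equation}\label{psi}
\psi(x)=\prod_{j=1}^d\sqrt{\frac2{L+1}}\,\sin\frac{\pi kx_j}{L+1},
\qquad x\in Q,
\end{equation}
is a normalized eigenvector of $A_Q$ with eigenvalue
$$
\lambda_{L,k}=2d\cos\frac{\pi k}{L+1}.
$$
A given nonempty open subinterval of $(-2d,2d)$ contains some $\lambda_{L,k}$
for every large $L$. Extend $\psi$ by zero. A site outside $Q$ has at most one
neighbor in $Q$, and each of the $2d$ faces of $Q$ carries mass at most
$2/(L+1)$. Hence
\begin{equation}\label{flux}
\sum_{x\notin Q}|(A\psi)(x)|^2\le\frac{4d}L .
\end{equation}

For $R\ge L+2$ let $\Lambda=\{-R,\ldots,R\}^d$, viewed as a discrete torus, with
adjacency matrix $A_\Lambda$. Put $T=A_\Lambda-iyu$ on $\ell^2(\Lambda)$, and let
$K_\Lambda$ be given by (\ref{Kiy}) with $A_\Lambda$ in place of $A$. As before
$\|K_\Lambda\|\le1$.

\begin{definition}
The cube $Q$ is a {\em trap} at level $y$ if $u_x\le y^{-3}$ for $x\in Q$ and
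$u_x\ge1$ for $x\in\Lambda\setminus Q$.
\end{definition}

\begin{lemma}\label{lem_trap}
Fix $L,k,R$ and let $\lambda=\lambda_{L,k}$. For all large $y$, whenever $Q$ is
a trap at level $y$, the matrix $T$ has an eigenvalue $\mu$ with
$$
|\mu-\lambda|\le\frac{4d+1}{Ly}.
$$
\end{lemma}

\noindent{\sc Proof.}
Suppose this fails along a sequence $y\to\infty$ of levels and corresponding
traps. Passing to a subsequence, the restriction of $u$ to $\Lambda\setminus Q$
converges to some $\bar u\ge1$.

Write $\mu=\lambda+\zeta/y$ with $\zeta$ in a bounded set. The block of
$\mu-T$ on $\Lambda\setminus Q$ is $iyu+O(1)$. It is invertible, with inverse
$-i(yu)^{-1}+O(y^{-2})$. The Schur complement on $Q$ is therefore
$$
S(\zeta)=\lambda-A_Q+y^{-1}(\zeta+i\Gamma)+o(y^{-1}),\qquad
\Gamma=1_QA_\Lambda1_{\Lambda\setminus Q}\,\bar u^{-1}\,
1_{\Lambda\setminus Q}A_\Lambda1_Q\ge0 .
$$
It is holomorphic in $\zeta$, and the error is locally uniform. Let $\Pi$ be the
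orthogonal projection onto $\ker(A_Q-\lambda)$. Then
$$
(y\Pi+1-\Pi)S(\zeta)\to\Pi(\zeta+i\Gamma)+(1-\Pi)(\lambda-A_Q).
$$
The limit is block triangular for the splitting $\ran\Pi\oplus\ker\Pi$. Its
determinant is a nonzero constant times $\det(\zeta+i\Pi\Gamma\Pi)$, taken on
$\ran\Pi$. It vanishes at $\zeta=-i\tau$, where $\tau$ is the smallest
eigenvalue of $\Pi\Gamma\Pi$ on $\ran\Pi$. By (\ref{flux}),
$0\le\tau\le\langle\psi,\Gamma\psi\rangle\le4d/L$. Hurwitz's theorem shows that,
for large $y$ in the sequence, $\det S$ has a zero with $|\zeta|<(4d+1)/L$.
This gives an eigenvalue of $T$, a contradiction.
\qed\\

Under (H1), weakly absorbing sites are so rare that a torus of fixed size
reproduces $J_m$ up to any prescribed power of $1/y$. The proof uses
exponential weights in the manner of Combes and Thomas \cite{comtho73}.

\begin{lemma}\label{lem_torus}
Assume (H1) and fix $\lambda\in\R$, $h>0$ and $M>0$. If $R$ is large enough,
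then for all large $y$ and all $1\le m\le y^2$,
$$
\Bigl|J_m(\lambda,h,iy)-\frac1{|\Lambda|}\,\E\operatorname{tr}K_\Lambda^m\Bigr|
\le y^{-M}.
$$
\end{lemma}

\noindent{\sc Proof.}
Translation invariance on the torus gives
$|\Lambda|^{-1}\E\operatorname{tr}K_\Lambda^m
=\E\langle\delta_0,K_\Lambda^m\delta_0\rangle$.
Call a site $x$ weak if $u_x<y^{-1/2}$. By (H1), the probability that $\Lambda$
contains at least $R/4$ weak sites is at most $2^{|\Lambda|}y^{-R/(8p)}$.

Assume that there are fewer than $R/4$ weak sites. Call
$r\in\{0,\ldots,R-1\}$ good if no site with $|x|_\infty\in\{r,r+1\}$ is weak. At
least $R/2$ values of $r$ are good. For $y\ge4d^2$ define on $\Lambda$
$$
\varphi(x)=\#\{r\text{ good}\;|\;r<|x|_\infty\}\cdot\log\frac{\sqrt y}{2d}.
$$
The function $\varphi$ changes only along edges of the torus whose endpoints
both satisfy $yu_x\ge\sqrt y$. Along such an edge
$|\sinh(\varphi(x)-\varphi(x'))|\le\sqrt y/(4d)$. For $f\in\ell^2(\Lambda)$ it
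follows that
$$
\bigl|\re\langle f,ie^\varphi A_\Lambda e^{-\varphi}f\rangle\bigr|
\le\sum_x|f(x)|^2\sum_{x'\sim x}|\sinh(\varphi(x)-\varphi(x'))|
\le\langle f,yuf\rangle .
$$
So $e^\varphi K_\Lambda^{-1}e^{-\varphi}$ has real part at least $1$, and
$\|e^\varphi K_\Lambda e^{-\varphi}\|\le1$. Write
$\partial\Lambda=\{|x|_\infty=R\}$. Since $\varphi(0)=0$, we obtain for all
$j\ge0$
\begin{equation}\label{shell}
\|1_{\partial\Lambda}K_\Lambda^j\delta_0\|\le
\Bigl(\frac{2d}{\sqrt y}\Bigr)^{R/2}.
\end{equation}

Embed $\ell^2(\Lambda)$ in $\ell^2(\Z^d)$. For $f\in\ell^2(\Lambda)$ one has
$$
(K-K_\Lambda)f=\frac ihK(A_\Lambda-A)K_\Lambda f,\qquad
\|(A_\Lambda-A)f\|\le4d\|1_{\partial\Lambda}f\| .
$$
Insert this in
$K^m\delta_0-K_\Lambda^m\delta_0
=\sum_{j=0}^{m-1}K^{m-1-j}(K-K_\Lambda)K_\Lambda^j\delta_0$
and use (\ref{shell}). This gives
$$
\|K^m\delta_0-K_\Lambda^m\delta_0\|\le
\frac{4dm}h\Bigl(\frac{2d}{\sqrt y}\Bigr)^{R/2}.
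$$
On the event that was excluded, the left hand side is at most $2$. The total
error is $O(y^{2-R/4}+y^{-R/(8p)})$, and the lemma follows.
\qed

\section{Escape rates}\label{sec_escape}

This section contains the lower bounds that contradict (\ref{upper}). Under
(H1) a trap has a probability that is polynomially small in $y$, so that we
have to wait for a time $m$ of order $y\log y$ to see it. Under (H2) a time of
order $y$ suffices.

\begin{proposition}\label{prop_H1}
Assume (H1). Let $h,\kappa>0$, $\lambda=\lambda_{L,k}$ and
$m=\lceil\kappa y\log y\rceil$. Then
$$
\liminf_{y\to\infty}\;y^{a}\re J_m(\lambda,h,iy)>0,\qquad
a=3pL^d+\frac{(4d+1)\kappa}{hL}.
$$
\end{proposition}

\noindent{\sc Proof.}
Put $M=a+1$ and fix $R\ge L+2$ for which Lemma~\ref{lem_torus} applies.
Constants below may depend on all of these choices, but not on $y$ or $u$. We
have
$$
\operatorname{tr}K_\Lambda^m=\sum_\mu t(\mu),\qquad
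t(\mu)=\Bigl(1+\frac ih(\mu-\lambda)\Bigr)^{-m},
$$
where the sum runs over the eigenvalues of $T$ with their algebraic
multiplicities. We claim that for large $y$, for every $u$ and every eigenvalue
$\mu$,
\begin{equation}\label{phase}
|t(\mu)|\le y^{-M}\qquad\text{or}\qquad\re t(\mu)\ge\tfrac12|t(\mu)| .
\end{equation}

Write $\mu=\xi-i\eta$; here $\eta\ge0$ because $u\ge0$. If $|t(\mu)|>y^{-M}$,
then
$$
\Bigl(1+\frac\eta h\Bigr)^2+\frac{(\xi-\lambda)^2}{h^2}
<y^{2M/m}\le e^{2M/(\kappa y)} .
$$
So $\eta=O(y^{-1})$ and $\xi-\lambda=O(y^{-1/2})$. Let $\Sigma$ be the finite
set of all eigenvalues of principal submatrices of $A_\Lambda$.
Proposition~\ref{prop_tangent} in Appendix~\ref{sec_dissipative} gives
$\delta>0$ with $\dist(\xi,\Sigma)=O(y^{-1-\delta})$. The set $\Sigma$ contains
$\lambda$, and for large $y$ its point nearest to $\xi$ is $\lambda$. Thus
$\xi-\lambda=O(y^{-1-\delta})$ and
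$$
|\arg t(\mu)|\le\frac{m|\xi-\lambda|}h=O(y^{-\delta}\log y).
$$
This proves (\ref{phase}).

By (H1), the probability that $Q$ is a trap at level $y$ is at least
$$
y^{-3pL^d}\,\P(u_0\ge1)^{|\Lambda|}.
$$
On this event Lemma~\ref{lem_trap} provides an eigenvalue $\mu$ with
$$
|t(\mu)|\ge\exp\Bigl(-\frac{(4d+1)m}{hLy}\Bigr)
\ge\tfrac12\,y^{-(4d+1)\kappa/(hL)}>y^{-M}
$$
for large $y$. The second alternative in (\ref{phase}) applies to this
eigenvalue. Every other term, on or off the event, has real part at least
$-y^{-M}$. Therefore
$$
\frac1{|\Lambda|}\re\E\operatorname{tr}K_\Lambda^m\ge
\frac{\P(u_0\ge1)^{|\Lambda|}}{4|\Lambda|}\,y^{-a}-y^{-M}.
$$
Lemma~\ref{lem_torus} and $M=a+1$ complete the proof.
\qed\\

Under (H2) the sites with $u_x=0$ may percolate, and we work in infinite
volume. The limit taken below is of the kind known from the quantum Zeno
effect; compare \cite{becdatsal21}.

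\begin{proposition}\label{prop_H2}
Assume (H2). Let $h>0$ and $\lambda=\lambda_{L,k}$. There is $c_L>0$ so that
for all $s>0$
$$
\lim_{y\to\infty}J_{\lceil sy\rceil}(\lambda,h,iy)\ge c_L\,e^{-4ds/(hL)} .
$$
In particular the limit exists and is real.
\end{proposition}

\noindent{\sc Proof.}
Fix a configuration and let $S=\{x\;|\;u_x=0\}$. By (H2), $u$ is bounded away
from zero on the complement $S^c$. Write $A_S=1_SA1_S$ on $\ell^2(S)$ and let
$\Pi$ be the projection onto $\ker(A_S-\lambda)\subset\ell^2(S)$. Put
$$
K_0=1_S\Bigl(1+\frac ih(A_S-\lambda)\Bigr)^{-1}1_S,\qquad
\Gamma=1_SA1_{S^c}\,u^{-1}\,1_{S^c}A1_S\ge0 .
$$
By the spectral theorem $\|K_0\|\le1$, and $K_0^j\to\Pi$ strongly as
$j\to\infty$.

The block of $K^{-1}$ on $S^c$ is $yu/h+O(1)$. The Schur complement on $S$ is
$$
1+\frac ih(A_S-\lambda)+\frac{\Gamma}{hy}+O(y^{-2}).
$$
Block inversion shows that $D_y=y(K-K_0)$ converges in norm to an operator $D$
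with $1_SD1_S=-K_0\Gamma K_0/h$. In particular $\Pi D\Pi=-\Pi\Gamma\Pi/h$.

With $m=\lceil sy\rceil$, expand
$$
K^m=\sum_{n=0}^my^{-n}\sum_{j_0+\cdots+j_n=m-n}
K_0^{j_0}D_yK_0^{j_1}\cdots D_yK_0^{j_n}.
$$
The inner sum has $\binom mn$ terms. So the $n$th summand has norm at most
$C^n/n!$, with $C$ independent of $n$ and of large $y$. For fixed $n$ and $j$,
the fraction of terms in which some $j_i$ is at most $j$ tends to zero. The
$n$th summand therefore converges strongly to $s^n\Pi(D\Pi)^n/n!$. We conclude
that, strongly,
$$
K^m\to X=\Pi\,e^{-s\Pi\Gamma\Pi/h}\,\Pi\ge0 .
$$
Translation invariance and dominated convergence give
$$
\lim_{y\to\infty}J_m(\lambda,h,iy)
=L^{-d}\,\E\sum_{x\in Q}\langle\delta_x,X\delta_x\rangle
\ge L^{-d}\,\E\langle\psi,X\psi\rangle ,
$$
with $\psi$ as in (\ref{psi}). With a positive probability, depending only on
$L$, one has $u=0$ on $Q$ and $u\ge1$ at all sites outside $Q$ that are adjacent
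to $Q$. On this event $\Pi\psi=\psi$, and
$\langle\psi,\Gamma\psi\rangle\le4d/L$ by (\ref{flux}). Jensen's inequality then
gives $\langle\psi,X\psi\rangle\ge e^{-4ds/(hL)}$.
\qed\\

\noindent{\sc Proof of Theorem~\ref{thm_main}.}
Let the boundary value $1$ be regular and take ${\cal E}$ from
Proposition~\ref{prop_upper}. Suppose that $W\notin{\cal E}$ and that the
density of states is analytic at a point of ${\cal B}_W^+$. We obtain $I,h,c,C$
as in (\ref{upper}). Choose $L$ so large that $(4d+1)/(hL)\le c/2$ and that $I$
contains some $\lambda=\lambda_{L,k}$.

Under (H1) take $\kappa>6pL^d/c$ and $m=\lceil\kappa y\log y\rceil$. Then
(\ref{upper}) gives $|J_m|\le Cy^{-c\kappa}$. But the exponent in
Proposition~\ref{prop_H1} satisfies $a\le3pL^d+c\kappa/2<c\kappa$, a
contradiction. Under (H2), (\ref{upper}) and Proposition~\ref{prop_H2} give
$c_Le^{-cs/2}\le Ce^{-cs}$ for all $s>0$, again a contradiction.

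The statement on ${\cal B}_W^-$ follows by applying this to $-v$ and taking the
union of the two polar sets.
\qed

\section{One dimensional random operators}\label{sec_1D}

Let $d=1$ and let $v_0$ be uniformly distributed. At a real energy $E$ the
eigenvalue equation defines a random diffeomorphism
$$
q\mapsto\frac1{E-Wv-q}
$$
of the circle $\R\cup\{\infty\}$, with bounded noise as in \cite{zmahom07}. Its
two boundary maps, with $v=\pm1$, are both hyperbolic precisely if
$E\notin{\cal B}_W$. As in \cite{zmahom07}, we get regularity in the parameter
from a compact transfer operator whose derivative is a boundary term. Here the
operator acts on holomorphic functions.\\

\noindent{\sc Proof of Theorem~\ref{thm_gap} for $d=1$.}
Outside the spectrum there is nothing to prove, so let $|E|<W-2$. Choose
$\delta\in(0,1)$ so small that $\re(z+W)>2+\delta$ and $\re(z-W)<-2-\delta$ on
$$
U=\{z\;|\;|\re z-E|<\delta,\ \im z>-\delta\}.
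$$
Let ${\cal A}$ be the space of functions holomorphic on the open unit disc and
continuous on its closure, with the supremum norm. For $|\zeta|>2$ the map
$q\mapsto1/(\zeta-q)$ sends the closed unit disc into its interior. Hence
$$
(C_\zeta f)(q)=f\Bigl(\frac1{\zeta-q}\Bigr)
$$
defines a compact operator on ${\cal A}$, holomorphic in $\zeta$. For $z\in U$
put
$$
P_z=\frac1{2W}\int_{z-W}^{z+W}C_\zeta\,d\zeta,\qquad
M_n(z)=\frac1{2W}\int_{z-W}^{z+W}\zeta^{-n}\,d\zeta ,
$$
integrating along a path in $\{|\zeta|\ge2+\delta\}$ that passes above the
origin. The operator $P_z$ is compact and holomorphic in $z$, with derivative
$(C_{z+W}-C_{z-W})/(2W)$. Moreover $|M_n(z)|\le C(2+\delta)^{-n}$, locally
uniformly in $z$. For $\im z>4$ the path can be taken straight, and the
integrals are expectations over $\zeta=z-Wv_0$.

On ${\cal A}_0=\{f\in{\cal A}\;|\;f(0)=0\}$ define
$\tilde P_zf=P_zf-(P_zf)(0)$. For $\im z>4$ the Schwarz lemma gives
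$\|\tilde P_z\|\le2/3$. A holomorphic family $1-\tilde P_z$ on a connected open
set, with $\tilde P_z$ compact, has a meromorphic inverse as soon as it is
invertible at one point \cite{ste68}. So $(1-\tilde P_z)^{-1}$ is meromorphic on
$U$.

For $\im z>4$, let $q_\pm=\langle\delta_{\pm1},(z-H_\pm)^{-1}\delta_{\pm1}\rangle$,
where $H_\pm$ are the restrictions of $H_W$ to the two half lines on either side
of $0$. The variables $q_-,q_+,v_0$ are independent and $|q_\pm|<1$. The Schur
complement formula shows that the common distribution $\pi_z$ of $q_\pm$ is
stationary, $\pi_z(P_zf)=\pi_z(f)$, and that
\begin{equation}\label{g1D}
g_W(z)=\E\,\frac1{z-Wv_0-q_--q_+}
=\sum_{j,k\ge0}\binom{j+k}jM_{j+k+1}(z)\,\pi_z(q^j)\,\pi_z(q^k).
\end{equation}
For $f\in{\cal A}_0$ and $\tilde f=(1-\tilde P_z)^{-1}f$ one has
$f=\tilde f-P_z\tilde f+(P_z\tilde f)(0)$. Stationarity gives
$$
\pi_z(f)=\bigl(P_z(1-\tilde P_z)^{-1}f\bigr)(0).
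$$
Together with $\pi_z(1)=1$, this continues $\pi_z$ to a meromorphic function on
$U$ with values in the dual of ${\cal A}$. Since $\|q^j\|=1$ and
$\sum_n2^n(2+\delta)^{-n}<\infty$, the right hand side of (\ref{g1D}) is
meromorphic on $U$. It coincides with $g_W$ on $U\cap\{\im z>0\}$.

By Wegner's estimate \cite{weg81}, $N_W$ has a density bounded by $1/(2W)$. So
$\im g_W$ is bounded on the upper half plane. A function with a pole at $E$ has
unbounded imaginary part on every upper half disc centered at $E$. The
continuation is therefore holomorphic at $E$.
\qed

\section{Case studies}\label{sec_cases}

We finish with the two distributions that are used most often.

\subsection{The uniform distribution}\label{sec_uniform}

\noindent{\sc Proof of Theorem~\ref{thm_gap} for $W\ge4d$.}
We follow the expansion in walks of \cite{edwtho71}. Let $|E|<W-2d$. For
$\im z>2d$ the Neumann series gives
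\begin{equation}\label{walks}
g_W(z)=\sum_{n\ge0}\ \sum_{\gamma}\ \prod_{x\in\gamma}M_{n_x(\gamma)}(z).
\end{equation}
Here $\gamma$ runs over the at most $(2d)^n$ walks of $n$ steps from $0$ to $0$,
the product is over the distinct sites of $\gamma$, and $n_x(\gamma)$ is the
number of visits to $x$, so that $\sum_xn_x(\gamma)=n+1$. The moments
$M_k(z)=\E(z-Wv_0)^{-k}$ are
$$
M_1(z)=\frac{\log(z+W)-\log(z-W)}{2W},\qquad
M_k(z)=\frac{(z-W)^{1-k}-(z+W)^{1-k}}{2W(k-1)},\quad k\ge2 .
$$
They continue holomorphically across $(-W,W)$. On the segment from $E$ to
$E+i(2d+1)$ one has $|z\pm W|>2d$. With $b=W/d\ge4$ one also has
$$
(2W|M_1(z)|)^2\le\pi^2+\log^2(b-1)\le\pi^2+(b-2)^2<b^2 ,
$$
that is, $|M_1(z)|<1/(2d)$. So there is $\varrho\in(2d,W]$ with
$|M_1|\le1/\varrho$ and $|z\pm W|\ge\varrho$ on a convex neighborhood of the
segment. There $|M_k|\le\varrho^{1-k}/W\le\varrho^{-k}$ for $k\ge2$. The series
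(\ref{walks}) is dominated by $\sum_n(2d)^n\varrho^{-n-1}$ and continues $g_W$
across $E$.
\qed\\

\noindent{\sc Proof of Theorem~\ref{thm_uniform}.}
Both boundary values satisfy (H1) with $p=2$. The spectrum is $[-W-2d,W+2d]$,
which equals ${\cal B}_W$ if $W\le2d$. Combine Theorems~\ref{thm_gap} and
\ref{thm_main}.
\qed\\

For $d=1$ the density of states is $C^\infty$ on $\R$ \cite{simtay85}. For
$W\notin{\cal E}$ it is thus a smooth function that fails to be analytic exactly
on ${\cal B}_W$. The same set governs the Lyapunov exponent $\gamma_W(E)$ of the
transfer matrices.

\begin{proposition}
Let $d=1$, let $v_0$ be uniformly distributed and let
$W\in(0,\infty)\setminus{\cal E}$. Then $\gamma_W$ is real analytic at $E$ if and
only if $E\notin{\cal B}_W$.
\end{proposition}

\noindent{\sc Proof.}
The Thouless formula \cite{carlac90} states that
$\gamma_W(z)=\int\log|z-E'|\,dN_W(E')$. As $N_W$ has a bounded density,
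$\gamma_W$ is continuous on $\C$. On the upper half plane it is harmonic and
$2\partial_z\gamma_W=g_W$. If $g_W$ continues across $E$, then near $E$ the
function $\gamma_W|_\R$ is the real part of a primitive of $g_W$, hence real
analytic. Conversely, suppose that $\gamma_W|_\R$ has a holomorphic extension
$f$ near $E$. Then $\gamma_W-\re f$ is harmonic on an upper half disc and
vanishes on its diameter. It extends harmonically by reflection, so that $g_W$
continues across $E$. Apply Theorem~\ref{thm_uniform}.
\qed

\subsection{The Bernoulli distribution}

Let $v_0$ take the two values $\pm1$, with arbitrary positive probabilities.
Both boundary values satisfy (H2), and the spectrum equals ${\cal B}_W$ for every
$W$. Theorem~\ref{thm_main} gives the following statement.

\begin{proposition}
In every dimension, and for all $W>0$ outside a polar set, the density of
states of the Bernoulli model is analytic at no point of the spectrum.
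\end{proposition}

\appendix

\section{Eigenvalues of dissipative matrices}\label{sec_dissipative}

Add an arbitrary diagonal absorption to a Hermitian matrix. We show that the
eigenvalues can reach the real axis only at finitely many points, and only
within cusps around the vertical direction. No upper bound on the absorption is
assumed. The inner product is linear in the second argument.

\begin{proposition}\label{prop_tangent}
Let $A$ be a Hermitian matrix indexed by a finite set $\Lambda$, and let
$\Sigma$ be the set of all eigenvalues of its principal submatrices $A_S$,
$\emptyset\ne S\subset\Lambda$. There are $C,\delta,t_0>0$ with the following
property. If $D\ge0$ is diagonal, $0<t\le t_0$, and $\xi-i\eta$ is an eigenvalue
of $A-iD$ with $\eta\le t$, then
$$
\dist(\xi,\Sigma)\le Ct^{1+\delta}.
$$
\end{proposition}

\noindent{\sc Proof.}
For a normalized eigenvector $\psi$ of $A-iD$ with eigenvalue $\xi-i\eta$,
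\begin{equation}\label{reim}
\xi=\langle\psi,A\psi\rangle,\qquad\eta=\langle\psi,D\psi\rangle\ge0 .
\end{equation}
Let $\Phi(t)$ be the supremum of $\dist(\xi,\Sigma)$ over all $D$ and all
eigenvalues with $\eta\le t$. It is finite by (\ref{reim}). By the
Tarski--Seidenberg theorem $\Phi$ is a semialgebraic function of $t>0$. Such a
function either vanishes for small $t$ or is asymptotic to $bt^r$ as $t\to0$,
with $b\ne0$ and $r$ rational, since it is given by a Puiseux series; see
\cite{boccosroy98}. It therefore suffices to prove $\Phi(t)=o(t)$.

Take $t_n\to0$, diagonal matrices $D_n\ge0$, and normalized eigenvectors
$\psi_n$ of $A-iD_n$ with eigenvalues $\mu_n=\xi_n-i\eta_n$, where
$\eta_n\le t_n$. We show that $\dist(\xi_n,\Sigma)=o(t_n)$ along a subsequence.
We may assume that $\xi_n\to\lambda$ and that $D_n(x)\to D_\infty(x)\in[0,\infty]$
for each $x$. Put $S=\{x\;|\;D_\infty(x)<\infty\}$ and split $\psi_n=f_n+g_n$,
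with $f_n$ supported in $S$ and $g_n$ supported outside $S$. By (\ref{reim}),
$D_n(x)|\psi_n(x)|^2\le t_n$ for all $x$. Hence
\begin{equation}\label{small}
\|g_n\|^2=o(t_n),\qquad\|(D_n-D_\infty)f_n\|^2=o(t_n).
\end{equation}
For the second estimate, use
$D_n(x)^2|\psi_n(x)|^2\le D_n(x)t_n$ where $D_\infty(x)=0$, and
$|\psi_n(x)|^2=O(t_n)$ where $0<D_\infty(x)<\infty$. In particular
$\|f_n\|\to1$ and $S$ is nonempty.

Let $T_0=A_S-iD_\infty$ on $\ell^2(S)$. The eigenvalue equation on $S$ reads
\begin{equation}\label{onS}
(T_0-\mu_n)f_n=i(D_n-D_\infty)f_n-1_SAg_n .
\end{equation}
By (\ref{small}) the right hand side has norm $o(t_n^{1/2})$. It follows that
$F=\ker(T_0-\lambda)$ is nontrivial. For $f\in F$, the imaginary part of
$\langle f,(T_0-\lambda)f\rangle=0$ gives $D_\infty f=0$. Thus
$$
F=\ker(A_S-\lambda)\cap\ker D_\infty=\ker(T_0^*-\lambda).
$$
So $\lambda\in\Sigma$, both $F$ and $F^\perp$ are invariant under $T_0$, and
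$T_0-\lambda$ is invertible on $F^\perp$. Write $f_n=f_n'+f_n''$ with
$f_n'\in F$ and $f_n''\in F^\perp$. Projecting (\ref{onS}) onto $F^\perp$ gives
$\|f_n''\|^2=o(t_n)$. Altogether
$$
\psi_n=f_n'+e_n,\qquad e_n=f_n''+g_n,\qquad\|e_n\|^2=o(t_n).
$$

The vector $(A-\lambda)f_n'$ vanishes on $S$ and equals $Af_n'$ outside $S$. By
(\ref{reim}),
$$
\xi_n-\lambda=\langle\psi_n,(A-\lambda)\psi_n\rangle
=2\re\langle g_n,Af_n'\rangle+O(\|e_n\|^2).
$$
Outside $S$ the eigenvalue equation reads
$Af_n'=iD_ng_n+\mu_ng_n-Ae_n$. The term $\langle g_n,iD_ng_n\rangle$ is purely
imaginary, and $\mu_n$ is bounded. Hence
$\re\langle g_n,Af_n'\rangle=O(\|e_n\|^2)$, and $\xi_n-\lambda=o(t_n)$ as
required.
\qed

\end{document}
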